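\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{State}[Theorem]{Statement}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\R{\mathbb{R}}
\def\Sph{\mathbb{S}}
\def\Hyp{\mathbb{H}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\Acal{\mathcal{A}}
\def\Gcal{\mathcal{G}}
\def\Vcal{\mathcal{V}}
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\Vol{\operatorname{Vol}}
\def\Per{\operatorname{Per}}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\def\hn{\widehat\nabla}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Incompressibility and rigidity of Einstein fillings]
{Incompressibility and Rigidity of Einstein Fillings of $\T^n$ and $\Sph^1\times\Sph^{n-1}$}
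\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp lower bound for the depth at which a circle at infinity can become null-homologous in a Poincar\'e--Einstein manifold. Two rigidity results follow, for all $n\ge3$ and with no assumption on the interior topology. First, the AdS soliton is the unique filling of a product of circles with least renormalized volume; in particular, the Horowitz--Myers conjecture holds for all static vacuum metrics. Second, $\Hyp^{n+1}/\Z$ is the only filling of $\Sph^1\times\Sph^{n-1}$ exactly when the circle is too long for an AdS--Schwarzschild filling to exist.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{HM}, Horowitz and Myers proposed a positive energy theorem whose ground state has negative mass. Its Riemannian form is the following.

\begin{State}[Horowitz--Myers conjecture]\label{HMconj}
Consider the complete, asymptotically locally hyperbolic $n$-manifolds with scalar curvature at least $-n(n-1)$ whose conformal infinity is a given product of circles. The least mass is attained only by the AdS soliton in which a shortest circle bounds a disc.
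\end{State}

The sharp results in this direction rest on topological hypotheses. For $n\le7$, Hao, Hu, Liu and Shi \cite{HHLS} show that the mass aspect cannot be everywhere negative if the torus at infinity is incompressible. They also show that $\Hyp^n/\Z^{n-2}$ is rigid under a hypothesis of this kind, and is not rigid without it. Brendle and Hung \cite{BH1,BH2} prove Statement~\ref{HMconj} for $n\le7$, provided that the projection onto $n-2$ of the circles extends over the interior. A scalar curvature bound cannot imply such a hypothesis when $n\ge4$, because surgery along a loop costs arbitrarily little scalar curvature.

We show that for Einstein metrics the required incompressibility is automatic, down to exactly the depth at which it fails for the model metrics.

Throughout, $n\ge3$. An \emph{Einstein filling} of a closed Riemannian manifold $(M^n,\gamma)$ is a $C^2$ conformally compact manifold\footnote{We take $X$ and $M$ to be connected and orientable, and $\gamma$ to be smooth.} $(X^{n+1},g)$ with $\Ric_g=-ng$ and conformal infinity $(M,[\gamma])$. By \cite{CDLS,FG}, outside a compact set we have $X=[r_0,\infty)\times M$ and
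\begin{equation}\label{FG}
g=r^{-2}dr^2+r^2\gamma_r,\qquad \gamma_r=\gamma-r^{-2}P+O(r^{-3}).
\end{equation}
Here $P$ is the Schouten tensor of $\gamma$, and the expansion may be differentiated. We measure depth by the function $s$ that equals $\log r$ on the end and $\log r_0-\dist(\,\cdot\,,\{r\ge r_0\})$ elsewhere. Let $O\subset X$ be an open set with compact complement. A map $\theta\colon M\to\R/2\pi\Z$ is said to \emph{extend over} $O$ if some continuous map $O\to\R/2\pi\Z$ agrees with $\theta$ for large $r$.

\begin{Theorem}\label{depth}
Let $(X,g)$ be an Einstein filling of $(M,\gamma)$. Let $\theta\colon M\to\R/2\pi\Z$ be a non-constant harmonic map, and put $\Lambda=\max_M|d\theta|$.
\begin{enumerate}
\item[$(a)$] If $R_\gamma\ge0$, then $\theta$ extends over $\{s>\log(2^{1-2/n}\Lambda/n)\}$.
\item[$(b)$] If $\frac{n(n-2)}{n-1}R_\gamma>n\Lambda^2-2|d\theta|^2$ on $M$, then $\theta$ extends over $X$.
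\end{enumerate}
\end{Theorem}

When $|d\theta|$ is constant, the condition in $(b)$ is $R_\gamma>\frac{n-1}{n}|d\theta|^2$.

To describe the extremal cases, for $k\ge-1$ put
\begin{equation}\label{model}
f(u)=u^2+k-(1+k)u^{2-n},\qquad \tau_k=\frac{n+(n-2)k}{2},\qquad
h_k=\frac{du^2}{f(u)}+\frac{f(u)}{\tau_k^2}\,d\vartheta^2,
\end{equation}
where $u\ge1$ and $\vartheta\in\R/2\pi\Z$. Then $h_k$ is a smooth, complete metric on a plane $D_k$ with center $o=\{u=1\}$. An \emph{AdS soliton} is a warped product $(D_0\times F,\,h_0+u^2g_F)$, where $F$ is a flat $(n-1)$-torus. Its core $\{o\}\times F$ lies exactly at the depth given in $(a)$. If $k>0$ and $F$ is the sphere of curvature $k$, then $h_k+u^2g_F$ is an AdS--Schwarzschild metric. The one with $k=n/(n-2)$ shows that $(b)$ is sharp.

Our first application concerns tori. For a flat torus $(\T,\gamma)$, let $\sigma=\sigma(\T,\gamma)$ be the largest number for which there are $\dim\T$ affine maps $\theta_i\colon\T\to\R/2\pi\Z$ with linearly independent differentials and $|d\theta_i|\le2\pi/\sigma$. For a product of circles, $\sigma$ is the length of the shortest one. Write $X_R=X\setminus\{r>R\}$. The \emph{renormalized volume} of an Einstein filling of $(\T^n,\gamma)$ is
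\[
\Vcal(X,g)=\lim_{R\to\infty}\Bigl(\Vol(X_R)-\frac{R^n}{n}\Vol(\T^n,\gamma)\Bigr).
\]

\begin{Theorem}\label{torus}
Every Einstein filling $(X,g)$ of a flat torus $(\T^n,\gamma)$ satisfies
\[
\Vcal(X,g)\ge-\frac1{2n}\Bigl(\frac{4\pi}{n\sigma}\Bigr)^n\Vol(\T^n,\gamma).
\]
Equality holds if and only if $(X,g)$ is an AdS soliton whose $\vartheta$-circle has length $\sigma$ in $(\T^n,\gamma)$.
\end{Theorem}

A \emph{static filling} of a flat torus $(\T^{n-1},\gamma)$ is a complete manifold $(N^n,g_N)$ without boundary, together with a function $V>0$, such that
\[
\nabla^2V=V(\Ric_{g_N}+ng_N),\qquad \Delta V=nV,
\]
and such that $V^{-1}$ is a defining function for a $C^2$ compactification $V^{-2}g_N$ with boundary metric $\gamma$. These equations describe the critical points of the mass in Statement~\ref{HMconj}. A static filling has an expansion
\[
g_N=r^{-2}dr^2+r^2\Bigl(\gamma+\frac{\kappa}{nr^{n}}+O(r^{-n-1})\Bigr),
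\]
and its \emph{mass} is $m=\int_{\T^{n-1}}\tr_\gamma\kappa$.

\begin{Cor}\label{static}
Every static filling of $(\T^{n-1},\gamma)$ satisfies
\[
m\ge-\Bigl(\frac{4\pi}{n\sigma}\Bigr)^n\Vol(\T^{n-1},\gamma).
\]
Equality holds if and only if $(N,g_N)$ is isometric to $(D_0\times F',\,h_0+u^2g_{F'})$, where $F'$ is a flat $(n-2)$-torus and the $\vartheta$-circle has length $\sigma$ at infinity. In particular, Statement~\ref{HMconj} holds among static metrics of arbitrary topology.
\end{Cor}

Our second application concerns $\Sph^1_L\times\Sph^{n-1}$, the product of a circle of length $L$ and the unit sphere. For every $L$ it is filled by the hyperbolic manifold $\Hyp^{n+1}/\Z$. For $L\le2\pi/\sqrt{n(n-2)}$ it is also filled by AdS--Schwarzschild metrics, as Hawking and Page \cite{HP} observed for $n=3$. We show that this is the whole range of non-uniqueness.

\begin{Theorem}\label{cylinder}
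If $L>2\pi/\sqrt{n(n-2)}$, then every Einstein filling of $\Sph^1_L\times\Sph^{n-1}$ is isometric to $\Hyp^{n+1}/\Z$, where $\Z$ is generated by a translation of length $L$ along a geodesic.
\end{Theorem}

\begin{Remark}\quad
\begin{enumerate}
\item[$(1)$] Apart from the expansions at infinity, the proofs of the three theorems use only the inequality $\Ric_g\ge-ng$.
\item[$(2)$] We do not prove Statement~\ref{HMconj} for non-static metrics. Also, the bounds in Theorem~\ref{torus} and Corollary~\ref{static} hold for every flat torus, but they are attained only when the torus splits off a circle of length $\sigma$.
\end{enumerate}
\end{Remark}

\noindent\textbf{Additional notes on the literature.}
$(a)$~Witten and Yau \cite{WY}, and Cai and Galloway \cite{CG}, showed that $\pi_1(M)\to\pi_1(X)$ is onto when $R_\gamma\ge0$. Theorem~\ref{depth} concerns the kernel of this map.
$(b)$~Galloway, Surya and Woolgar \cite{GSW} characterized the soliton among static metrics of negative mass, assuming convexity at infinity and a topological condition. The relation between static mass and renormalized volume appears in \cite{GW}.
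$(c)$~Chang, Yang and Zhang \cite{CYZ} obtained the conclusion of Theorem~\ref{cylinder} for all sufficiently large $L$, and for non-positively curved fillings. For static four-dimensional fillings, the sharp threshold occurs in the work of Harvie and Wang \cite{HW}.
$(d)$~Our main tool is an elliptic system for maps $X\to D_k$ that propagates the property of being $1$-Lipschitz. It is a nonlinear, vector-valued version of Lee's eigenfunction estimate \cite{Lee}, which Qing \cite{Qing} applied to the rigidity of $\Hyp^{n+1}$. Affine connections similar to ours were used by Li and Xia \cite{LX} for Reilly-type formulas.
$(e)$~The volume estimate uses Gromov's $\mu$-bubbles \cite{Gr2}; see \cite{Zhu} for their use under curvature bounds stronger than a scalar one. We avoid their singularities by means of the regularized graphs of Schoen and Yau \cite{SY}.

\medskip
\noindent\textbf{Organization of this article.}
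Theorem~\ref{depth} is proved in Section~\ref{secDepth}, and Theorem~\ref{cylinder} in Section~\ref{secCyl}. Section~\ref{secTorus} contains the proofs of Theorem~\ref{torus} and Corollary~\ref{static}. It is independent of Section~\ref{secCyl} and relies on Appendix~\ref{app}.

From now on, $r$ is extended to a smooth positive function on $X$, with $r\le r_0$ off the end. We write $\phi=O_1(r^{-j})$ if $|\phi|+|\nabla\phi|_g\le Cr^{-j}$.

\section{An incompressibility result}\label{secDepth}

We shall construct a $1$-Lipschitz map $U\colon X\to D_k$ whose angular coordinate tends to $\theta$. This coordinate extends $\theta$ away from $U^{-1}(o)$, and the Lipschitz bound forces $U^{-1}(o)$ to lie deep inside $X$.

\subsection{A Bochner formula}

Write $h=h_k$. On $D_k$ we have $\nabla^2u=\frac12f'h$, and the Gauss curvature is $-\frac12f''$. Put
\[
\alpha=\nabla\log u,\qquad c=\tfrac12(n-2)(1+k)u^{-n}\ge0,
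\]
so that $f'/(2u)=1+c$ and $-\frac12f''=-1+(n-1)c$. Define a torsion-free connection on $D_k$ by
\[
\hn_YZ=\nabla_YZ+h(Y,Z)\,\alpha .
\]
Since $\nabla_Y\alpha=(1+c)Y-h(Y,\alpha)\alpha$, we have
\begin{equation}\label{affine1}
\hn_Y\alpha=(1+c)Y,\qquad \hn_Yh^{-1}=\alpha\otimes Y+Y\otimes\alpha .
\end{equation}
The curvature of $\hn$ differs from that of $\nabla$ by $h(Z,W)\hn_Y\alpha-h(Y,W)\hn_Z\alpha$. Hence
\begin{equation}\label{affine2}
\widehat R(Y,Z)W=nc\,\bigl(h(Z,W)Y-h(Y,W)Z\bigr).
\end{equation}

For a map $U\colon X\to D_k$, consider the equation
\begin{equation}\label{system}
\tr_g\hn dU=(n+1)\,\alpha .
\end{equation}
Let $U_i=dU(e_i)$, where $e_i$ is an orthonormal frame on $X$, and set
\[
B_{ij}=\hn_iU_j-g_{ij}\alpha,\qquad G=\sum_iU_i\otimes U_i,\qquad \Psi=G-h^{-1}.
\]
The tensor $B$ is symmetric, and \eqref{system} says that it is trace-free. We use $h$ to regard $G$ as an endomorphism. Thus $U$ is $1$-Lipschitz if and only if $G\le I$.

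\begin{Lemma}\label{bochner}
If $U$ solves \eqref{system}, then, summing over repeated indices,
\begin{equation}\label{bochnerEq}
\tfrac12\hn_j\hn_j\Psi=B_{ij}\otimes B_{ij}+(\Ric_g+ng)_{ij}\,U_i\otimes U_j+nc\,\bigl(G-(\det G)I\bigr).
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{affine1}, we have $\hn_j\Psi=B_{ij}\otimes U_i+U_i\otimes B_{ij}$. Commuting derivatives and using \eqref{affine1}--\eqref{system}, we find
\begin{align*}
\hn_jB_{ij}&=(n+1)\hn_i\alpha+\Ric_{ij}U_j+\widehat R(U_j,U_i)U_j-\hn_i\alpha\\
&=n(1+c)U_i+\Ric_{ij}U_j+nc\,\bigl(GU_i-(\tr G)U_i\bigr).
\end{align*}
Since $B$ is trace-free, $B_{ij}\otimes\hn_jU_i=B_{ij}\otimes B_{ij}$. The formula now follows from the identity $G^2-(\tr G)G=-(\det G)I$.
\end{proof}

If $G$ has eigenvalues $\lambda_1\ge\lambda_2$, then $G-(\det G)I$ has eigenvalues $\lambda_1(1-\lambda_2)$ and $\lambda_2(1-\lambda_1)$. So every term on the right of \eqref{bochnerEq} is non-negative when $G\le I$.

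\begin{Lemma}\label{strong}
Let $U$ solve \eqref{system} on a connected open set, with $G\le I$. Then either $\lambda_1<1$ everywhere or $\lambda_1\equiv1$. In the second case, if $k>-1$, then $G\equiv I$ and $B\equiv0$.
\end{Lemma}

\begin{proof}
At a point $p$, choose a unit covector $\xi$ with $\Psi(\xi,\xi)=\lambda_1-1$. Extend it by $\hn$-parallel transport along the geodesics from $p$. By \eqref{bochnerEq}, we have $\Delta(\Psi(\xi,\xi))\ge0$ at $p$. The function $\phi=\Psi(\xi,\xi)/|\xi|^2$ touches $\lambda_1-1$ from below at $p$. There it satisfies $\Delta\phi\ge-C(|\nabla\phi|+|\phi|)$, with $C$ locally bounded in $p$. The strong maximum principle in the barrier sense \cite{Cal} gives the first assertion.

If $\lambda_1\equiv1$, then $\Psi(\xi,\xi)$ has a maximum at $p$, so $c\,(1-\lambda_2)=0$ at $p$. For $k>-1$ this gives $\Psi\equiv0$, and then $B\equiv0$ by \eqref{bochnerEq}.
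\end{proof}

We need \eqref{system} in two systems of coordinates. The equation says that the usual tension field of $U$ is $(n+1-E)\alpha$, where $E=\tr G$. Writing $u$ and $\vartheta$ for the components of $U$, we obtain
\begin{gather}
(\Delta-n-1)u=k(n+1-E)u^{-1}-(1+k)\bigl(n+1-\tfrac n2E\bigr)u^{1-n},\label{ueq}\\
\dv\bigl(f(u)\nabla\vartheta\bigr)=0\qquad\text{where }u>1.\label{theq}
\end{gather}
On the other hand, $Z=\sqrt{u^2-1}\,e^{i\vartheta}$ identifies every $D_k$ with $\mathbb C$, and in this chart $h_k$ is smooth in $(Z,k)$. For $k=-1$, the plane $D_k$ is the hyperboloid in $\R^{2,1}$ and $Z$ is its spatial projection. In that case $\hn$ is the flat connection of $\mathbb C$ and $\alpha=Z$, so \eqref{system} becomes
\begin{equation}\label{linear}
\Delta Z=(n+1)Z .
\end{equation}

\subsection{Estimates near infinity}

Let $\theta$ be as in Theorem~\ref{depth}, and let $J=R_\gamma/(2n-2)$. By \eqref{FG}, we have $\Delta s=n+Jr^{-2}+O(r^{-3})$ and $\Delta\theta=O(r^{-4})$. Hence, for $b\in C^\infty(M)$,
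\begin{equation}\label{approx}
(\Delta-n-1)(r+br^{-1})=(J-2nb)\,r^{-1}+O(r^{-2}).
\end{equation}
Given $k\ge-1$ and $\ell>0$, put $A=\ell\tau_k$ and $q=\ell|d\theta|_\gamma$, and define
\[
u_0=A(r+br^{-1}),\qquad\text{where}\quad A^2(J-2nb)=k(n-q^2).
\]
We impose the boundary condition
\begin{equation}\label{bc}
u=u_0,\qquad \vartheta=\theta\qquad\text{on }\partial X_R .
\end{equation}

\begin{Lemma}\label{asymp}
Let $(k,\ell)$ range over a compact set, and let $R$ be large. Suppose that $U$ solves \eqref{system} and \eqref{bc} on $X_R$, and that either $G\le I$ or $k=-1$. Then $u\le Cr$ on $X_R$, and on $\{r_1\le r\le R\}$ we have
\begin{equation}\label{decay}
u-u_0=O_1(r^{-2}),\qquad \vartheta-\theta=O_1(r^{-3}).
\end{equation}
In the orthonormal frame of $D_k$ given by the directions $\partial_u$ and $\partial_\vartheta$,
\begin{equation}\label{Gexp}
G_{11}=1+\frac{k(n-2q^2)-2A^2J}{nA^2r^2}+O(r^{-3}),\quad G_{12}=O(r^{-2}),\quad G_{22}=q^2+O(r^{-1}).
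\end{equation}
The radius $r_1$ and all constants are independent of $R$, $U$, $k$ and $\ell$.
\end{Lemma}

\begin{proof}
The domains $X_R$ have uniformly bounded geometry, up to the boundary. So each pointwise bound below yields the same bound for the gradient, by $W^{2,p}$ estimates on unit balls. We use the barrier
\begin{equation}\label{barrier}
(\Delta-n-1)r^{-2}=-\bigl(3(n-1)+o(1)\bigr)r^{-2}.
\end{equation}

Suppose first that $G\le I$, and extend $u_0$ smoothly over $X$. By \eqref{ueq} and \eqref{approx}, the function $(\Delta-n-1)(u-u_0)$ is bounded. The maximum principle gives $u-u_0=O_1(1)$. Thus $\vartheta$ is defined on a region $\{r_1\le r\le R\}$, where $|\nabla\vartheta|\le C/r$. Integrating inwards from $\partial X_R$, we see that $w=\vartheta-\theta$ lifts to a uniformly bounded real function that vanishes on $\partial X_R$.

Let $\mathcal L=\Delta+\<\nabla\log f(u),\nabla\,\cdot\,\>$. Since $\nabla\log f(u)=2\nabla s+O(r^{-1})$, equation \eqref{theq} gives
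\[
\mathcal Lw=-\mathcal L\theta=O(r^{-2}),\qquad \mathcal Lr^{-j}=-j\bigl(n+2-j+o(1)\bigr)r^{-j}.
\]
After increasing $r_1$, we conclude that $w=O_1(r^{-2})$. Therefore
\[
E=\frac{|\nabla u|^2}{f}+\frac{f}{\tau_k^2}|\nabla\vartheta|^2=1+q^2+O(r^{-1}).
\]
By the choice of $b$, we now have $(\Delta-n-1)(u-u_0)=O(r^{-2})$. So $u-u_0=O_1(r^{-2})$ by \eqref{barrier}. This improves the bound on $\mathcal L\theta$ to $O(r^{-4})$, and hence $w=O_1(r^{-3})$.

Suppose next that $k=-1$, so that $A=\ell$. Put $Z_0=\sqrt{u_0^2-1}\,e^{i\theta}$ near infinity, and extend it smoothly. By \eqref{approx} and the choice of $b$,
\[
(\Delta-n-1)Z_0=Ae^{i\theta}\bigl(J-2nb+nA^{-2}-|d\theta|^2\bigr)r^{-1}+O(r^{-2})=O(r^{-2}).
\]
Then \eqref{linear} and \eqref{barrier} give $Z-Z_0=O_1(r^{-2})$, which implies \eqref{decay}.

Finally, \eqref{decay} gives $|\nabla u|^2-f(u)=-4A^2b-k+O(r^{-1})$ and $\<\nabla u,\nabla\vartheta\>=O(r^{-2})$. This proves \eqref{Gexp}.
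\end{proof}

\subsection{The continuity argument}

\begin{Prop}\label{exist}
Let $k_1\ge-1$ and $\ell>0$. Suppose that on $M$ we have
\begin{equation}\label{cond}
q<1\qquad\text{and}\qquad k(n-2q^2)<\ell^2\tau_k^2\,\frac{R_\gamma}{n-1}\quad\text{for all }k\in[-1,k_1].
\end{equation}
Then \eqref{system} has a solution $U\colon X\to D_{k_1}$ that satisfies $G\le I$ and \eqref{decay}.
\end{Prop}

\begin{proof}
Fix a large $R$. By \eqref{Gexp} and \eqref{cond}, every solution covered by Lemma~\ref{asymp}, with $k\in[-1,k_1]$, has $G<I$ on $\partial X_R$. It also satisfies $|Z|<C_R$ for a fixed constant $C_R$.

Write \eqref{system} as $(\Delta-n-1)Z=\Phi_k(Z,dZ)$, where $\Phi$ is smooth and $\Phi_{-1}=0$. For $Z\in C^1(X_R,\mathbb C)$, let $\mathcal T_k(Z)$ be the solution $Z'$ of $(\Delta-n-1)Z'=\Phi_k(Z,dZ)$ with boundary values \eqref{bc}. This defines a compact homotopy, whose fixed points are smooth. Consider the bounded open set
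\[
\mathcal O=\bigl\{(k,Z)\in[-1,k_1]\times C^1(X_R,\mathbb C):\ G<I\text{ and }|Z|<C_R\text{ on }X_R\bigr\}.
\]
A fixed point in $\overline{\mathcal O}$ has $G<I$ on $\partial X_R$, and hence on $X_R$ by Lemma~\ref{strong}. So there are no fixed points on $\partial\mathcal O$.

The map $\mathcal T_{-1}$ is constant, and its value solves \eqref{linear}. For this solution $c=0$, so \eqref{bochnerEq} shows that $\Psi(\xi,\xi)$ is subharmonic for every constant covector $\xi\ne0$. It is negative on $\partial X_R$, and therefore the solution lies in $\mathcal O$. The Leray--Schauder degree is thus $1$ for every $k$, and a solution with $G<I$ exists for $k=k_1$. Now let $R\to\infty$. A subsequence converges, by Lemma~\ref{asymp} and elliptic regularity.
\end{proof}

\begin{Cor}\label{limit}
If $R_\gamma\ge0$ and $\ell\le1/\Lambda$, then \eqref{system} has a solution $U\colon X\to D_0$ that satisfies $G\le I$ and \eqref{decay}.
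\end{Cor}

\begin{proof}
Condition \eqref{cond} holds whenever $k_1<0$ and $\ell<1/\Lambda$. The estimates of Lemma~\ref{asymp} are uniform in $(k_1,\ell)$, so we may pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{depth}]
Let $U\colon X\to D_k$ satisfy $G\le I$ and \eqref{decay}, and put
\[
d_k=\lim_{u\to\infty}\Bigl(\int_1^uf^{-1/2}-\log u\Bigr).
\]
Then $\dist(U,o)=s+\log A+d_k+o(1)$ at infinity. Each point $p\in X$ is the origin of a ray along which $s$ increases with unit speed. Hence
\begin{equation}\label{deep}
\dist(U(p),o)\ge s(p)+\log A+d_k,
\end{equation}
and the inequality is strict if $G<I$. By \eqref{decay}, the map $\vartheta$ can be modified to equal $\theta$ near infinity. So $\theta$ extends over $X\setminus U^{-1}(o)$.

$(a)$ Apply Corollary~\ref{limit} with $\ell=1/\Lambda$, so that $A=n/(2\Lambda)$. On $D_0$ we have $u=\cosh^{2/n}(nt/2)$, where $t$ is the distance to $o$. Thus $d_0=\frac2n\log2$, and the claim follows from \eqref{deep}.

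$(b)$ The hypothesis implies that $R_\gamma>0$. For $\ell$ slightly smaller than $1/\Lambda$, it also gives
\[
n-2q^2<\ell^2\,n(n-2)\,\frac{R_\gamma}{n-1}.
\]
Since $\tau_k^2\ge n(n-2)k$, condition \eqref{cond} holds for every $k_1$. From $f\le u^2+k$ we get $d_k\ge\log2-\log(1+\sqrt{1+k})$, while $A$ grows linearly in $k$. As $s$ is bounded below, \eqref{deep} shows that $U$ omits $o$ when $k$ is large.
\end{proof}

\section{Rigidity of $\Hyp^{n+1}/\Z$}\label{secCyl}

Let $(X,g)$ be as in Theorem~\ref{cylinder}. Let $x$ be arc length on $\Sph^1_L$, and let $y\in\Sph^{n-1}\subset\R^n$. The map $\theta=2\pi x/L$ has $|d\theta|^2<n(n-2)$, and $R_\gamma=(n-1)(n-2)$. By Theorem~\ref{depth}$(b)$, it extends over $X$. So there is an infinite cyclic cover $\widetilde X\to X$ on which $x$ extends to a smooth function, and the generating deck transformation adds $L$ to $x$.

We shall map $\widetilde X$ isometrically onto the hyperboloid by solutions of $\Delta v=(n+1)v$. For such functions we have Lee's identity \cite{Lee}:
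\begin{equation}\label{lee}
\tfrac12\Delta\bigl(|\nabla v|^2-v^2\bigr)=|\nabla^2v-vg|^2+(\Ric_g+ng)(\nabla v,\nabla v)\ge0 .
\end{equation}
The solutions grow exponentially in $x$, so we first need barriers. Say that a function $v$ on $\widetilde X$ has \emph{type $a$} if $e^{-ax}v$ descends to $X$. Call $a$ \emph{admissible} if there is a smooth superharmonic function $\omega_a$ of type $a$ with $C^{-1}\le e^{-ax}\omega_a\le C$.

\begin{Lemma}\label{eigen}
Suppose that $|a|\le1$ and that $2a$ is admissible. Then $\Delta v=(n+1)v$ has a positive solution $v_a$ of type $a$ such that $|\nabla v_a|\le v_a$ and
\[
e^{-ax}v_a=r+b_ar^{-1}+O_1(r^{-2}),\qquad b_a=\frac{n-2+2a^2}{4n}.
\]
\end{Lemma}

\begin{proof}
Let $v^0=e^{ax}(r+b_ar^{-1})$. Since $J=(n-2)/2$, formula \eqref{approx} gives $(\Delta-n-1)v^0=O(r^{-2})e^{ax}$. The function $\omega=\omega_{2a}^{1/2}$ is superharmonic. So $\omega^{-1}(\Delta-n-1)\omega$ is an operator on $X$ whose zeroth-order coefficient is at most $-(n+1)$. Over each $X_R$ there is therefore a positive solution of type $a$ with boundary values $v^0$, and it satisfies $|v-v^0|\le C\omega$. The barrier $r^{-2}e^{ax}$ improves this to $|v-v^0|\le Cr^{-2}e^{ax}$. Letting $R\to\infty$ gives $v_a$.

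The function $Q=|\nabla v_a|^2-v_a^2$ is subharmonic and has type $2a$. At infinity,
\[
e^{-2ax}Q\longrightarrow a^2-4b_a=\frac{(n-2)(a^2-1)}{n}\le0.
\]
The maximum principle, applied to $Q/\omega_{2a}$ on $X$, gives $Q\le0$.
\end{proof}

\begin{Lemma}\label{admissible}
Every $a$ with $|a|\le5/2$ is admissible.
\end{Lemma}

\begin{proof}
It is enough to find a positive function $\eta$ of type $a$ with $\Delta\eta<0$ and $e^{-ax}\eta$ bounded. Indeed, since $n>2$, the function $e^{ax}(1+C_1r^{-2})$ is superharmonic for large $r$ if $C_1$ is large. Adding a large multiple of $\eta$ makes it superharmonic everywhere.

For $v=v_a$ as in Lemma~\ref{eigen}, the bound $|\nabla v|\le v$ gives
\[
\Delta v^{-5/2}\le-\tfrac52\bigl(n-\tfrac52\bigr)v^{-5/2}<0 .
\]
Since $0$ is admissible, $v_0$ exists. As $|\nabla x|$ and $\Delta x$ are bounded, the choice $\eta=e^{ax}v_0^{-5/2}$ shows that all small $a$ are admissible. Next, if $a$ is admissible and $|a|\le2$, the choice $\eta=v_{a/2}^{-5/2}$ shows that $-\frac54a$ is admissible. The lemma follows by iteration.
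\end{proof}

\begin{proof}[Proof of Theorem~\ref{cylinder}]
On the end of $\widetilde X$, define a map to Minkowski space $\R^{n+1,1}$ by
\[
Y_0=\Bigl(\bigl(r+\tfrac1{4r}\bigr)\cosh x,\ \bigl(r+\tfrac1{4r}\bigr)\sinh x,\ \bigl(r-\tfrac1{4r}\bigr)y\Bigr).
\]
It takes values in the hyperboloid $\Hyp^{n+1}$. By \eqref{FG}, the metric it induces agrees with $g$ up to a relative error $O(r^{-3})$. The functions $v_{\pm1}$ exist by the two lemmas. As in the first part of the proof of Lemma~\ref{eigen}, there is also a solution $Y'\colon X\to\R^n$ of $\Delta Y'=(n+1)Y'$ with $Y'=(r-\frac1{4r})y+O_1(r^{-2})$. Put
\[
Y=\bigl(\tfrac12(v_1+v_{-1}),\ \tfrac12(v_1-v_{-1}),\ Y'\bigr)\colon\ \widetilde X\to\R^{n+1,1}.
\]

For $\xi\in\R^{n+1,1}$, the function
\[
Q_\xi=|\nabla\<Y,\xi\>|^2-\<Y,\xi\>^2-\<\xi,\xi\>
\]
is subharmonic by \eqref{lee}. The corresponding expression vanishes on $\Hyp^{n+1}$, so $|Q_\xi|\le Cr^{-1}e^{2|x|}$. For every $\epsilon>0$, the subharmonic function $Q_\xi-\epsilon(\omega_{5/2}+\omega_{-5/2})$ is thus negative outside a compact subset of $\widetilde X$. It follows that
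\begin{equation}\label{Qneg}
Q_\xi\le0\qquad\text{for all }\xi\in\R^{n+1,1}.
\end{equation}

The function $\rho=-\<Y,Y\>=v_1v_{-1}-|Y'|^2$ descends to $X$ and tends to $1$ at infinity. Taking $\xi=Y(p)$ in \eqref{Qneg} gives $\rho^2\ge\rho$ at $p$. By continuity, $\rho\ge1$ everywhere. Now let $\xi_0,\dots,\xi_{n+1}$ be an orthonormal basis of $\R^{n+1,1}$ with $\xi_0$ parallel to $Y(p)$. By \eqref{Qneg}, at $p$ we have
\[
\sum_i\<dY(e_i),dY(e_i)\>=\sum_{j=1}^{n+1}|\nabla\<Y,\xi_j\>|^2-|\nabla\<Y,\xi_0\>|^2\le n+1.
\]
Therefore
\[
\tfrac12\Delta\rho=(n+1)\rho-\sum_i\<dY(e_i),dY(e_i)\>\ge(n+1)(\rho-1).
\]
The maximum principle gives $\rho\equiv1$, and equality holds throughout. So $Y$ maps into $\Hyp^{n+1}$. Its differential is a contraction by \eqref{Qneg} and has squared norm $n+1$, hence is an isometry. Since $\widetilde X$ is complete and connected, $Y$ is a global isometry. It conjugates the deck transformation to the boost $x\mapsto x+L$.
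\end{proof}

\section{Volume, mass and rigidity of the AdS soliton}\label{secTorus}

In this section $(X,g)$ is an Einstein filling of a flat torus $(\T^n,\gamma)$. Then \cite{CDLS,FG}
\begin{equation}\label{FGflat}
\gamma_r=\gamma+r^{-n}\gamma_{(n)}+O(r^{-n-1}),\qquad\tr_\gamma\gamma_{(n)}=0.
\end{equation}
Let $H=\Delta s$ on the end. The Riccati equation gives $(\partial_s+2)(H-n)=O(r^{-2n})$, and $H-n=o(r^{-2})$. Hence
\begin{equation}\label{Hdecay}
H=n+O(r^{-2n}),\qquad |\partial X_R|=R^n\Vol(\T^n,\gamma)+o(1).
\end{equation}

\subsection{The volume of an incompressible collar}

\begin{Prop}\label{collar}
Let $t=s+t_0$ for some $t_0\in\R$. Suppose that there is a continuous map $\Theta\colon\{t>0\}\to\T^n$ whose restriction to $\partial X_R$ has non-zero degree for large $R$. Then
\[
\Vcal(X,g)\ge-\tfrac2n\,e^{-nt_0}\Vol(\T^n,\gamma).
\]
\end{Prop}

The proof uses the functional $\Acal_\mu(\Omega)=\Per(\Omega)-\int_\Omega\mu$, defined on bounded sets of finite perimeter.

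\begin{Lemma}\label{perimeter}
In the setting of Proposition~\ref{collar}, for each $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. Let $\mu\in C^\infty(X)$ be positive, and suppose that
\begin{enumerate}
\item[$(a)$] $\mu^2-|\nabla\mu|>n^2$ on $X$;
\item[$(b)$] $\mu\ge C_\epsilon$ on $\{t\le\epsilon\}$;
\item[$(c)$] $\mu=n+O(r^{-\delta})$ for some $\delta\in(n+2,2n)$.
\end{enumerate}
Then $\Acal_\mu(\Omega)\ge\Acal_\infty:=\lim_{R\to\infty}\Acal_\mu(X_R)$ for every bounded set $\Omega$.
\end{Lemma}

\begin{proof}
The limit exists because $H-\mu$ is integrable on the end. Suppose that $\Acal_\mu(\Omega_0)<\Acal_\infty$. Let $R$ be large, with $\Omega_0\subset X_R$. Choose a smooth function $\mu'$ that equals $\mu$ on $X_{6R}$, equals $H$ outside $X_{12R}$, and lies between the two elsewhere. The constants below do not depend on $R$.

\emph{Step 1: $\Acal_{\mu'}$ has a minimizer, and every minimizer lies in $X_{2R}$.}
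Let $\nu$ be the outer normal of a bounded set $\Omega$. For almost every large $\varrho$, the divergence theorem for $\nabla s$ gives
\begin{equation}\label{calib}
\Acal_{\mu'}(\Omega)-\Acal_{\mu'}(\Omega\cap X_\varrho)
=\int_{\partial^*\Omega\setminus X_\varrho}\bigl(1-\<\nu,\nabla s\>\bigr)+\int_{\Omega\setminus X_\varrho}(H-\mu').
\end{equation}
The right side is non-negative for $\varrho\ge12R$, so a minimizer exists. Let $\Omega$ be any minimizer, and let $\Sigma=\partial\Omega$. Then \eqref{calib} yields
\begin{equation}\label{excess}
\int_{\Sigma\setminus X_\varrho}|\nu-\nabla s|^2\le C\varrho^{\,n-\delta}.
\end{equation}
By Fact~\ref{gmt}$(b)$, the part of $\Sigma$ outside $X_{R/2}$ is a $C^{1,1/4}$ hypersurface with uniform bounds, on which $\nu$ is close to $\nabla s$. It has mean curvature $\mu'$, and so it is smooth. Since $\nabla^2s(\nabla s,\cdot)=0$, on this part we have
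\[
\Delta_\Sigma s=H-\nabla^2s(\nu,\nu)-\mu'\<\nu,\nabla s\>=O(r^{-\delta})+O\bigl(|\nabla_\Sigma s|^2\bigr).
\]
The interior gradient estimate for linear equations and \eqref{excess} now give $|\nabla_\Sigma s|\le Cr^{(n-\delta)/2}$.

Because $\<\nu,\nabla s\>>0$, each radial line meets $\Sigma\setminus X_R$ at most once. Thus
\[
\Omega\setminus X_R=\{\log R<s<\phi\}
\]
for a continuous function $\phi\ge\log R$ on $\T^n$. Its Lipschitz constant with respect to $\gamma$ is at most $CR^{1+(n-\delta)/2}$, which tends to zero as $R\to\infty$. So either $\Omega\subset X_{2R}$, or $\phi>\log R$ everywhere. In the second case, using $\mu'>0$ and then \eqref{calib}, we get
\[
\Acal_{\mu'}(\Omega)\ge\Acal_{\mu'}(\Omega\cup X_R)\ge\Acal_\mu(X_R)-CR^{n-\delta}.
\]
For large $R$ the right side exceeds $\Acal_{\mu'}(\Omega_0)$, which is impossible.

\emph{Step 2: reduction to a closed manifold.}
Embed $X_{6R}$ isometrically in a closed orientable manifold $\widehat X$ of the same dimension. Choose $\hat\mu\in C^\infty(\widehat X)$ with $\hat\mu=\mu$ on $X_{4R}$, with $\hat\mu\le\mu$ on $X_{6R}$, and with $\hat\mu$ very negative outside $X_{5R}$. By Lemma~\ref{balls}, every minimizer of $\Acal_{\hat\mu}$ lies in $X_{6R}$. On subsets of $X_{6R}$ we have $\Acal_{\hat\mu}\ge\Acal_{\mu'}$, with equality on subsets of $X_{2R}$. By Step~1, every minimizer of $\Acal_{\hat\mu}$ therefore lies in $X_{2R}$. If $C_\epsilon$ is large, Lemma~\ref{balls} also shows that it contains $\{t<\epsilon/2\}$.

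Put $K_-=\{t\le0\}$ and $K_+=\widehat X\setminus\operatorname{int}X_{3R}$. The boundary of a smooth domain that contains $K_-$ and avoids $K_+$ is homologous to $\partial X_{3R}$ in $\{t>0\}$, so $\Theta$ has non-zero degree on it. This contradicts Lemma~\ref{nobubble}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{collar}]
Let $\mu_0(t)=n\coth(nt)$. For $\rho>0$ put
\[
y(\rho)=\Per\{t<\rho\},\qquad Y(\rho)=\lim_{T\to\infty}\Bigl(y(T)-\int_\rho^T\mu_0\,y\,dt\Bigr).
\]
By \eqref{Hdecay}, the limit exists, and $Y-y\to0$ at infinity. Since $|\nabla t|=1$ almost everywhere, the coarea formula gives $\Vol\{\rho<t<T\}=\int_\rho^Ty\,dt$.

We claim that $Y\le y$. Take $n'<n$ close to $n$, and $0<\epsilon<\rho$. Consider the function
\[
\min\bigl\{C_\epsilon+2n,\ n\coth\bigl(n'(t-\epsilon)_+\bigr)\bigr\}.
\]
It is Lipschitz, is smooth near infinity, and satisfies $(a)$ almost everywhere with a locally uniform margin. It also satisfies $(b)$ strictly, and $(c)$ with $\delta=2n'$; here we use $n\ge3$. Mollify it on a compact set, and apply Lemma~\ref{perimeter} to $\Omega=\{t<\rho\}$. The claim follows on removing the mollification and letting $\epsilon\to0$ and $n'\to n$.

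The function $\zeta(t)=\frac1n\tanh(nt/2)$ satisfies $\zeta'>0$ and $\zeta'+\mu_0\zeta=1$. Since $Y'=\mu_0y$, we obtain
\[
(\zeta Y)'=\zeta'Y+\mu_0\zeta y\le y .
\]
Moreover $\limsup_{\rho\to0}\zeta(\rho)Y(\rho)\le0$, because $Y$ is non-decreasing. Integrating, we find
\[
\Vol\{t<T\}\ge\zeta(T)Y(T)=\tfrac1n\,y(T)-\tfrac2n\,e^{-nT}y(T)+o(1).
\]
By \eqref{Hdecay}, this is the required inequality.
\end{proof}

\subsection{Two rigidity results}

\begin{proof}[Proof of Theorem~\ref{torus}]
Choose $\theta_1,\dots,\theta_n$ as in the definition of $\sigma$. Corollary~\ref{limit}, with $\ell=\sigma/2\pi$, gives maps $U^1,\dots,U^n\colon X\to D_0$, all with $A=n\sigma/4\pi$. Put
\[
t_0=\log A+\tfrac2n\log2,\qquad t=s+t_0.
\]
By \eqref{deep}, the compact set $K=\bigcup_i(U^i)^{-1}(o)$ lies in $\{t\le0\}$. The angular coordinates define a map $\Theta\colon X\setminus K\to\T^n$. On $\partial X_R$ it is homotopic to the covering map $(\theta_1,\dots,\theta_n)$. Proposition~\ref{collar} now gives the inequality, since $e^{-nt_0}=\frac14(4\pi/n\sigma)^n$.

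Suppose that equality holds. If every $U^i$ had $G<I$, then \eqref{deep} would be strict and $K$ would lie in $\{t<0\}$. We could then increase $t_0$ and obtain a strict inequality. So, by Lemma~\ref{strong}, one of the maps, say $U$, has $G\equiv I$ and $B\equiv0$. That is, $U$ is a Riemannian submersion with
\[
\nabla dU=(g-U^*h_0)\otimes\alpha .
\]
This tensor vanishes when one argument is horizontal, so the horizontal distribution is integrable with totally geodesic leaves. Evaluating it on vertical vectors shows that the fibers have second fundamental form $-g\otimes\nabla\log u$. Hence horizontal transport preserves the metric $u^{-2}g$ on the fibers. Since $X$ is complete and $D_0$ is simply connected,
\[
(X,g)=(D_0\times F,\ h_0+u^2g_F).
\]
By \eqref{decay}, the level sets of $u$ near infinity are graphs over $\T^n$. Their induced metrics, multiplied by $A^2u^{-2}$, converge uniformly to $\gamma$. Thus $(\T^n,\gamma)$ is isometric to $(\Sph^1\times F,\ \ell^2d\vartheta^2+A^2g_F)$. In particular $F$ is a flat torus, and the $\vartheta$-circle has length $\sigma$.

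Conversely, on such a soliton $t$ is the distance to the core, and the level sets of $t$ have area $2e^{-nt_0}\Vol(\T^n,\gamma)\sinh(nt)$. This gives equality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{static}]
Fix $L>\sigma$. The metric $g=g_N+V^2dz^2$ on $X=N\times\Sph^1_L$ is an Einstein filling of $\T^{n-1}\times\Sph^1_L$, and this torus has the same invariant $\sigma$. The function $r$ is invariant under the circle action. By \eqref{FGflat},
\[
V^2=r^2\Bigl(1-\frac{\tr_\gamma\kappa}{nr^n}+O(r^{-n-1})\Bigr).
\]
Since $\Delta_g\log V=n$, we have
\[
n\Vol(X_R)=\int_{\partial X_R}\partial_s\log V=|\partial X_R|+\tfrac12Lm+o(1).
\]
Thus $\Vcal(X,g)=Lm/(2n)$, and the inequality follows from Theorem~\ref{torus}.

If equality holds, then $X=D_0\times F$ is a soliton. On it $\Delta_g\log u=n$, so $\log(V/u)$ is harmonic. This function has a constant limit at infinity, and so it is constant. The Killing fields of the soliton preserve $u$, because the norm of its Weyl tensor is a non-zero multiple of $u^{-n}$. They are therefore combinations of $\partial_\vartheta$ and translations of $F$. Since $|\partial_z|=V$ is proportional to $u$, the field $\partial_z$ is a translation of $F$. Hence $N=X/\Sph^1$ has the stated form. Conversely, a direct expansion of $h_0+u^2g_{F'}$ gives $\tr_\gamma\kappa=-(4\pi/n\sigma)^n$.
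\end{proof}

\appendix

\section{$\mu$-bubbles}\label{app}

A set $\Omega$ is \emph{$C$-minimizing} if $\Per(\Omega)\le\Per(\Omega')+C\Vol(\Omega\triangle\Omega')$ for all compact perturbations $\Omega'$, the perimeters being compared locally. Minimizers of $\Acal_\mu$ with $|\mu|\le C$ have this property. So do epigraphs of smooth functions whose graphs have mean curvature bounded by $C$. The following is standard; see \cite[Part~III]{Mag}.

\begin{Fact}\label{gmt}
In a manifold of bounded geometry, $C$-minimizing sets have the following properties.
\begin{enumerate}
\item[$(a)$] Convergence in $L^1_{\rm loc}$ implies local Hausdorff convergence of the boundaries.
\item[$(b)$] Suppose that, in a unit ball centered on $\partial\Omega$, the normal $\nu$ is sufficiently close in $L^2(\partial^*\Omega)$ to a unit vector field with bounded derivative. Then near the center $\partial\Omega$ is a $C^{1,1/4}$ hypersurface with uniform bounds, and $\nu$ is uniformly close to that field.
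\end{enumerate}
\end{Fact}

We also use a weak form of Gromov's band width inequality \cite{Gr1}. In all dimensions, and without a spin assumption, it follows from \cite[Theorem~1.14]{CS} or from the cubical width inequality of \cite{BZ}, after passing to covers.

\begin{Fact}\label{band}
Let $W^d$ be a compact oriented Riemannian manifold with scalar curvature at least $c_0>0$. Suppose that there is a map of non-zero degree $W\to\T^{d-1}\times[0,1]$ that takes boundary to boundary. Then the distance between the preimages of the two boundary tori is bounded in terms of $d$ and $c_0$.
\end{Fact}

\begin{Lemma}\label{balls}
Let $\Omega$ minimize $\Acal_\mu$ in a manifold of dimension $n+1$, and let $\mathbf B$ be a geodesic ball of sufficiently small radius $\rho$. If $\mu>2(n+1)/\rho$ on $\mathbf B$, then $\mathbf B\subset\Omega$. If $\mu<-2(n+1)/\rho$ on $\mathbf B$, then $\mathbf B\cap\Omega=\varnothing$.
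\end{Lemma}

\begin{proof}
Let $d$ be the distance to the center. On $\mathbf B$, the field $\nabla d^2/(2\rho)$ has length at most $1$ and divergence at most $2(n+1)/\rho$, and it is the unit normal along $\partial\mathbf B$. Hence
\[
\Per(\Omega\cup\mathbf B)\le\Per(\Omega)+\frac{2(n+1)}{\rho}\Vol(\mathbf B\setminus\Omega).
\]
This gives the first claim. For the second, pass to complements.
\end{proof}

\begin{Lemma}\label{nobubble}
Let $(\widehat X^{n+1},g)$ be closed and oriented, and let $\mu\in C^\infty(\widehat X)$. Let $K_-$ and $K_+$ be disjoint compact sets, and let $O$ be the complement of their union. Suppose that
\[
\Ric_g\ge-ng\qquad\text{and}\qquad\mu^2-|\nabla\mu|>n^2\qquad\text{on }O.
\]
Suppose also that a continuous map $\Theta\colon O\to\T^n$ has non-zero degree on the boundary of every smooth open set that contains $K_-$ and whose closure avoids $K_+$. Then it is impossible that every minimizer of $\Acal_\mu$ contains a neighborhood of $K_-$ and avoids a neighborhood of $K_+$.
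\end{Lemma}

\begin{proof}
Assume that every minimizer does. The boundary of a minimizer may be singular, so we approximate the cylinder over it by smooth graphs.

\emph{Step 1: the graphs.}
For $\epsilon>0$, the equation
\[
\dv\frac{\nabla w_\epsilon}{\sqrt{\epsilon^2+|\nabla w_\epsilon|^2}}=\mu+w_\epsilon
\]
has a smooth solution with $|w_\epsilon|\le\max|\mu|$. Indeed, the maximum principle bounds both the solution and its gradient, and the continuity method applies as in \cite{SY}. This solution minimizes the functional
\[
\int\sqrt{\epsilon^2+|\nabla w|^2}+\mu w+\tfrac12w^2,
\]
which is uniformly convex in $L^2$. So, as $\epsilon\to0$, it converges in $L^2$ to the $BV$ minimizer $w$ of the functional with $\epsilon=0$.

By the coarea formula, the latter functional equals $\int\Acal_{\mu+a}(\{w<a\})\,da$ up to a constant, where $a$ runs over a large interval. The minimizers of $\Acal_{\mu+a}$ increase with $a$. Hence $\Omega_a=\{w<a\}$ minimizes $\Acal_{\mu+a}$ for almost every $a$ (cf.~\cite{Cham}). As such values of $a$ tend to $0$, the sets $\Omega_a$ subconverge to a minimizer of $\Acal_\mu$. By Fact~\ref{gmt}$(a)$, we can therefore fix $a$ and $c_0>0$ such that:
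\begin{itemize}
\item $\Vol\{w=a\}=0$;
\item $\Omega_a$ contains a neighborhood of $K_-$ and avoids a neighborhood of $K_+$;
\item $(\mu+a)^2-|\nabla\mu|>n^2+3c_0$ near $\partial\Omega_a$.
\end{itemize}

Let $\varphi=(w_\epsilon-a)/\epsilon$, and let $\Gcal\subset\widehat X\times\R$ be its graph. Its mean curvature $H_\Gcal=\mu+a+\epsilon\varphi$ is uniformly bounded, and its epigraph converges in $L^1_{\rm loc}$ to $\Omega_a\times\R$. Fix a large $T$, and put $\Gcal_T=\Gcal\cap\{|\varphi|<T\}$. For small $\epsilon$, Fact~\ref{gmt}$(a)$ shows that $\Gcal_T$ lies over a small neighborhood of $\partial\Omega_a$. Moreover $\varphi<-T$ on $K_-$, and $\varphi>T$ on $K_+$.

\emph{Step 2: scalar curvature.}
Let $v=(1+|\nabla\varphi|^2)^{-1/2}$ and $\nu=v\nabla\varphi$, and regard $H_\Gcal$ as a function on $\widehat X$. The Jacobi equation for vertical translations and the Gauss equation read
\begin{gather*}
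-v^{-1}\Delta_\Gcal v=|{\rm II}|^2+\Ric_g(\nu,\nu)+\nu(H_\Gcal),\\
R_\Gcal=R_g-2\Ric_g(\nu,\nu)+H_\Gcal^2-|{\rm II}|^2 .
\end{gather*}
We add them. Since $R_g-\Ric_g(\nu,\nu)\ge-n^2-nv^2$ and $\nu(\varphi)\ge0$, for small $\epsilon$ we obtain
\[
R_\Gcal-v^{-1}\Delta_\Gcal v\ge H_\Gcal^2-|\nabla\mu|-n^2-nv^2\ge2c_0-nv^2\qquad\text{on }\Gcal_T.
\]
Consequently,
\[
\int_{\Gcal_T}|\nabla\psi|^2+R_\Gcal\psi^2\ge\int_{\Gcal_T}(2c_0-nv^2)\psi^2\qquad\text{for all }\psi\in C_c^\infty(\Gcal_T).
\]
Now $0<v\le1$, and $\int_{\Gcal_T}v=\Vol\{|w_\epsilon-a|<\epsilon T\}\to0$. So $v^2\to0$ in $L^{(n+1)/2}(\Gcal_T)$. The graphs have bounded mean curvature, and hence satisfy a uniform Sobolev inequality \cite{MS}. For small $\epsilon$ this gives $\int nv^2\psi^2\le\int|\nabla\psi|^2+c_0\psi^2$. Thus $-2\Delta_\Gcal+R_\Gcal\ge c_0$ on $\Gcal_T$, with Dirichlet boundary conditions.

\emph{Step 3: the contradiction.}
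Let $\psi>0$ be a first eigenfunction of this operator on each component of $\Gcal_T$. The metric $g_\Gcal+\psi^2dz^2$ on $\Gcal_T\times\Sph^1$ has scalar curvature at least $c_0$. Choose $T'\in(T/2,T)$ such that $\pm T'$ are regular values of $\varphi$, and let $W=\{|\varphi|\le T'\}\times\Sph^1$. By the hypothesis on $\Theta$, the map
\[
(\Theta,z,\varphi)\colon W\to\T^{n+1}\times[-T',T']
\]
has non-zero degree. Since $|\nabla_\Gcal\varphi|\le1$, the preimages of the two boundary tori are at distance at least $T$. As $c_0$ does not depend on $T$, this contradicts Fact~\ref{band}.
\end{proof}

\end{document}
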